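\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SSO}{\operatorname{SO}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Id}{\operatorname{Id}}

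\begin{document}

\title[Automorphism groups of higher rank]{Automorphism groups of higher rank on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a semi-simple Lie group $G$ whose simple factors have real rank $\ge 2$. Suppose that $\Gamma$ acts on a compact K\"ahler manifold $X$ of any dimension $n$, with infinite image in cohomology. We show that the degrees of the elements of $\Gamma$ are governed by a complex linear representation of $G$ of dimension $\le n$. This gives, for every such $G$, the optimal lower bound for $n$. When the bound is attained, $\Gamma$ preserves an absolutely continuous probability measure. The main step is to prove that the Green currents of $\Gamma$ depend linearly on their cohomology classes.
\end{abstract}

\subjclass[2020]{32H50, 14J50, 22E40, 32U40, 37C85}
\keywords{automorphism, dynamical degree, Green current, lattice, Zimmer program}

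\maketitle

\section{Introduction}

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n$, and $L := H^{1,1}(X,\R)$. An automorphism $f$ acts on classes and currents by $f_* = (f^{-1})^*$. We write $\Aut(X)^*$ for the image of $\Aut(X)$ in $\GL(L)$. The {\it first dynamical degree} $d_1(f)$ is the spectral radius of $f^* \, | \, L$. It exceeds $1$ exactly when $f$ has positive entropy (cf.~\cite{DS04}).

Which semi-simple groups can appear in $\Aut(X)^*$? The known answers are in terms of the real rank. Dinh and Sibony \cite{DS04} proved that a commutative group whose non-trivial elements have positive entropy has rank $\le n-1$. Cantat \cite{Ca} deduced that a higher rank lattice which acts faithfully on $X$ has real rank $\le n$. Cantat and Zeghib \cite{CZ} classified the actions of lattices of real rank $\ge n-1$. Building on this, Campana, Wang and Zhang \cite[Theorem 1.1]{CWZ} showed that on a minimal projective threefold the semi-simple part of an automorphism group, if non-trivial, has real rank $1$ or is locally isomorphic to $\SL_3(\R)$ or $\SL_3(\C)$.

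The real rank does not distinguish $\SSO(2,5)$ from $\SSO(2,500)$, and it says nothing about an action once $n$ is large. The threefold result and the linear actions on complex tori suggest a more precise statement: a group of higher rank should act through an $n$-dimensional complex representation. We prove this for lattices, at the level of degrees, with no restriction on $n$.

Let $G$ be the group of real points of a simply connected semi-simple algebraic $\R$-group, {\it all of whose simple factors have real rank $\ge 2$}. Let $\Gamma \le G$ be a lattice, uniform or not, and let
$$\iota : \Gamma \to \Aut(X)^*$$
be a homomorphism. An action of $\Gamma$ on $X$ gives such an $\iota$, but we do not require that $\iota$ lift to $\Aut(X)$. An automorphism $f$ {\it lies over} $\gamma \in \Gamma$ if $f_* \, | \, L = \iota(\gamma)$.

\begin{theorem}\label{ThA}
Suppose that $\iota(\Gamma)$ is infinite. Then there are an integer $\nu$ with $1 \le \nu \le n$, a continuous representation $\rho : G \to \GL_{\nu}(\C)$ with no nonzero fixed vector, and a constant $C > 0$ such that
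$$C^{-1} \|\rho(\gamma)\|^2 \, \le \, \| \, f^* \, | \, L \, \| \, \le \, C \|\rho(\gamma)\|^2$$
whenever $f$ lies over $\gamma$. In particular, $d_1(f)$ is the square of the spectral radius of $\rho(\gamma)$.
\end{theorem}

Let $d(G)$ be the least dimension of a non-trivial complex representation of $G$. For $G$ simple, it depends only on the absolute type:
$$
\begin{array}{c|ccccccccc}
\text{type} & A_r & B_r \, (r \ge 3) & C_r & D_r \, (r \ge 4) & G_2 & F_4 & E_6 & E_7 & E_8 \\ \hline
d(G) & r+1 & 2r+1 & 2r & 2r & 7 & 26 & 27 & 56 & 248
\end{array}
$$

\begin{corollary}\label{CorA}
If $\iota(\Gamma)$ is infinite, then $\dim X \ge d(G)$. Hence if $\dim X < d(G)$, every homomorphism $\Gamma \to \Aut(X)$ maps a finite-index subgroup into $\Aut_0(X)$. For every $G$, the value $d(G)$ is attained by some lattice acting on an abelian variety.
\end{corollary}

This is the sharp form of Zimmer's problem for actions which are visible in the cohomology of a K\"ahler manifold. For a lattice in the split group $E_8$, it replaces the bound $n \ge 9$ of \cite{CZ} by $n \ge 248$. For a lattice in $\SSO(2,q)$ with $q \ge 5$, it replaces $n \ge 3$ by $n \ge q+2$.

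The key step is the following rigidity of Green currents.

\begin{theorem}\label{ThB}
Suppose that $\iota(\Gamma)$ is infinite. Then there are a subspace $0 \ne V \subseteq L$ on which $\Gamma$ acts through a representation of $G$ with no nonzero fixed vector, a closed convex $G$-invariant cone $V_+ \subset V$ of nef classes which spans $V$, and a {\rm linear} map $T$ from $V$ to the closed real $(1,1)$-currents with continuous local potentials, such that:
\begin{itemize}
\item[(1)] $T(v)$ has class $v$, and $T(v)$ is positive for $v \in V_+$.
\item[(2)] $f_*T(v) = T(\gamma v)$ whenever $f$ lies over $\gamma$.
\item[(3)] If $v$ is in the interior of $V_+$, then its numerical dimension is the integer $\nu$ of Theorem $\ref{ThA}$. The nonzero positive closed current $T(v)^{\nu}$ is invariant under every automorphism lying over $\Gamma$.
\end{itemize}
\end{theorem}

In the smallest possible dimension, the derivative itself is linear.

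\begin{theorem}\label{ThC}
Suppose that $\iota(\Gamma)$ is infinite and $\dim X = d(G)$. Then the automorphisms lying over $\Gamma$ preserve a probability measure $\mu$ which is absolutely continuous with respect to Lebesgue measure. For $\mu$-almost every $x$, the tangent space $T_xX$ carries a Hermitian inner product and an irreducible representation $\rho_x$ of $G$, such that
$$df_x \circ \rho_x(\gamma)^{-1} : T_xX \to T_{f(x)}X$$
is an isometry, almost everywhere, whenever $f$ lies over $\gamma$.
\end{theorem}

\begin{remark}
(1) The rank assumption cannot be dropped. The automorphism group of a generic Enriques surface is commensurable with a lattice in $\SSO(1,9)$ (cf.~\cite{BP}), whose Lie algebra has no non-trivial representation of dimension $\le 2$.

(2) Two natural questions are not settled here. We do not treat Zariski-dense subgroups of infinite covolume, which \cite{CWZ} allows in dimension three. Nor do we prove that $X$ in Theorem \ref{ThC} is bimeromorphic to a quotient of a torus; for groups of real rank $n-1$, this is in \cite{CZ}.

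(3) The results on Zimmer's conjecture for diffeomorphisms \cite{BFH, ABZ} bound the real dimension $2n$, and do not give Corollary \ref{CorA}. Cantat and Xie \cite{CX} bound the dimension of birational actions by a $p$-adic method, for lattices with the congruence subgroup property. Rodriguez Hertz and Wang \cite{RW} classify the real-analytic actions which preserve an ergodic smooth volume. We assume no invariant measure, and in general there is none: let $\SL_m(\Z)$ act on $E^m \times \mathbb{P}^{m-1}$, with $E$ an elliptic curve.

(4) Some ingredients are known. Nef highest weight orbits appear in \cite{CZ}. Lemma \ref{unique} adapts the usual construction of Green currents and the proof of their uniqueness (cf.~\cite{DS05}, and \cite{CD, FT} for large groups on surfaces). The use of singular elements of a Cartan subgroup follows the rigidity theory of Katok and Spatzier \cite{KS}. To our knowledge, the linearity of the currents (Proposition \ref{linear}) and the passage from it to a representation (Section \ref{rep}) are new.
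\end{remark}

\section{Lattices and Hodge theory}

In this section we fix the notation, state the results that we quote, and prove two elementary lemmas.

\begin{setup}{\bf Terminology and notation.}
Fix a K\"ahler form $\omega$ on $X$ with class $\kappa$ and $\kappa^n = 1$. Let $\Nef(X) \subset L$ be the closure of the K\"ahler cone. On $\Nef(X)$, the function $x \mapsto x \cdot \kappa^{n-1}$ is comparable to any norm $\|x\|$. Fix a linear map $\theta$ which assigns to each $x \in L$ a smooth closed real $(1,1)$-form of class $x$.

The group $G$ is connected, and every complex representation of its Lie algebra $\g$ integrates to $G$. Fix an Iwasawa decomposition $G = KAN$. Let $P = MAN$ be the corresponding minimal parabolic subgroup, and $A^+$ the open positive Weyl chamber. Roots and weights are the restricted ones, regarded as characters of $A$ or of its Lie algebra. Let $\dist$ be a left-invariant Riemannian distance on $G$.

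A function on $G$ is {\it regular} if it is a matrix coefficient of a finite-dimensional continuous representation. Sums, products and complex conjugates of regular functions are regular.
\end{setup}

\begin{setup}\label{quoted}{\bf Known results.}
\begin{itemize}
\item[(A)] (Superrigidity; \cite{Ma}, \cite[Theorem 3.7]{FM}.) We have $\iota(\gamma) = \pi(\gamma)c(\gamma)$. Here $\pi : G \to \GL(L)$ is a continuous representation, and $c : \Gamma \to \GL(L)$ is a homomorphism whose image has compact closure $Z$ commuting with $\pi(G)$. We write $gx$ for $\pi(g)x$. Also, $\Gamma$ is Zariski-dense in $G$.
\item[(B)] (\cite{LMR}, \cite[\S 2]{Sh}.) The group $\Gamma$ is finitely generated, and its word length satisfies $|\gamma| \le C\dist(e,\gamma) + C$. The function $\Gamma g \mapsto \dist(\Gamma, g)$ is integrable on $\Gamma \backslash G$.
\item[(C)] (Moore; cf.~\cite[Ch.~2]{Zi}.) In a unitary representation of $G$, a vector fixed by an element of $A^+$ is fixed by $G$.
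\item[(D)] (\cite{Fu}, \cite{Li}.) The stabilizer of a K\"ahler class in $\Aut(X)$ contains $\Aut_0(X)$ with finite index.
\item[(E)] (Hodge index theorem; \cite{DN} and a limit.) For nef classes $z_1, \dots, z_{n-2}$, the symmetric form $(x,y) \mapsto x \cdot y \cdot z_1 \cdots z_{n-2}$ on $L$ has at most one positive eigenvalue.
\item[(F)] (\cite{Ti}.) There are $\epsilon, C > 0$ such that $\int_X e^{-\epsilon w} \omega^n \le C$ for every $\omega$-plurisubharmonic $w$ with $\sup w = 0$.
\item[(G)] (\cite{BT}.) Wedge products of positive closed $(1,1)$-currents with continuous potentials are well defined, positive, closed and multilinear. They represent the cup product, and are continuous under locally uniform convergence of the potentials.
\end{itemize}
\end{setup}

{\it From now on we assume that $\iota(\Gamma)$ is infinite.} Then $\pi$ is non-trivial. Otherwise the average of $\kappa$ over $Z$ would be an invariant K\"ahler class, and $\iota(\Gamma)$ would be finite by (D).

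\begin{lemma}\label{poly}
\begin{itemize}
\item[(1)] A bounded regular function on $G$ is constant.
\item[(2)] Let $\Lambda$ be a finite measure on a compact metric space $Y$. Let $y \mapsto F_y$ be a continuous map from $Y$ to a finite-dimensional space of regular functions, with $F_y \ge 0$. If $\int F_y(g) \, d\Lambda(y)$ is bounded on $G$, then $F_y$ is constant for every $y \in \supp \Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
The one-parameter subgroups $u_t$ tangent to root spaces generate $G$, and a regular function is a polynomial in $t$ along each curve $gu_t$. This gives (1).

For (2), write $F_y(gu_t) = \sum_j c_j(y)t^j$. Let $j$ be the largest index such that $c_j$ is not identically zero on $\supp \Lambda$, if there is one. Since $F_y \ge 0$, we have $c_j \ge 0$ on $\supp \Lambda$, so $\int c_j \, d\Lambda > 0$. The boundedness of the integral forces $j = 0$. Hence $F_y(gu_t) = F_y(g)$ for all $y \in \supp\Lambda$, all $g$ and all $u_t$.
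\end{proof}

The next inequality is a weak form of the reverse Khovanskii--Teissier inequality (cf.~\cite{LX}).

\begin{lemma}\label{KT}
Let $x, y$ be nef classes with $y^k \cdot \kappa^{n-k} > 0$ for some $1 \le k \le n$. Then
$$\frac{x \cdot \kappa^{n-1}}{y \cdot \kappa^{n-1}} \, \le \, 2^{k-1} \, \frac{x \cdot y^{k-1} \cdot \kappa^{n-k}}{y^k \cdot \kappa^{n-k}} .$$
\end{lemma}

\begin{proof}
Set $a_j := x \cdot y^j \cdot \kappa^{n-j-1}$ and $b_j := y^j \cdot \kappa^{n-j}$. Then $b_j > 0$ for $j \le k$, since $C\kappa - y$ is nef for large $C$. For $0 \le j \le k-2$, let $Q$ be the form in (E) defined by $y^j \kappa^{n-j-2}$. It is negative semi-definite on the orthogonal complement of $y$. Apply the Cauchy--Schwarz inequality to the projections of $x$ and $\kappa$ to this complement. Since $Q(x,x) \ge 0$ and $Q(\kappa,\kappa) \ge 0$, we get
$$Q(x,\kappa) \, Q(y,y) \le 2 \, Q(x,y) \, Q(y,\kappa).$$
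That is, $a_j/b_{j+1} \le 2a_{j+1}/b_{j+2}$. The lemma follows by iteration.
\end{proof}

\section{Linearity of Green currents}\label{green}

A nonzero class $\xi \in L$ is a {\it Green class} if it is fixed by $Z$, if $G\xi \subset \Nef(X)$, and if $p\xi = \chi(p)\xi$ for all $p \in P$, for some non-trivial character $\chi : P \to \R_{>0}$.

Let $V_{\xi}$ be the span of $G\xi$. Its weight space of weight $\chi$ is $\R\xi$, and $\xi$ projects non-trivially to every irreducible summand. So $V_{\xi}$ is irreducible and non-trivial, with dominant highest weight $\chi$. Since $Z$ fixes $V_{\xi}$, the group $\Gamma$ acts on it through $\pi$.

\begin{lemma}\label{exist}
Let $a \in A^+$ be such that the weights of $L$ take distinct values at $a$. Let $\chi$ be the weight with the largest value. Then there is a Green class of weight $\chi$.
\end{lemma}

\begin{proof}
Since $\pi$ is non-trivial, $\chi(a) > 1$. The weight space $L_{\chi}$ is fixed pointwise by $N$, and is stable under $M \times Z$. Let $\pr : L \to L_{\chi}$ be the projection along the other weight spaces. Choose a K\"ahler class $\kappa'$ with $\pr(\kappa') \ne 0$.

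Embed $\Gamma$ as a lattice in $G \times Z$ by $\gamma \mapsto (\gamma, c(\gamma))$. By (C) and the density of $c(\Gamma)$ in $Z$, right translation by $a$ is ergodic on $\Gamma \backslash (G \times Z)$. Hence for almost every $x \in G \times Z$ we can write $xa^{k_j} = \gamma_j b_j$, with $k_j \to \infty$, $\gamma_j \in \Gamma$ and $b_j \to e$. Then
$$\chi(a)^{-k_j} \, \iota(\gamma_j)\kappa' = \chi(a)^{-k_j} \, x a^{k_j} b_j^{-1} \kappa' \, \longrightarrow \, x \pr(\kappa').$$
So $x\pr(\kappa')$ is nef for almost every $x$, and hence for every $x$. The average of $\pr(\kappa')$ over $M \times Z$ is nonzero, because $\Nef(X)$ contains no line. It is the required Green class.
\end{proof}

Let $V$ be the sum of all the $V_{\xi}$. Choose Green classes $\xi_1, \dots, \xi_s$ such that $V$ is the direct sum of the $V_i := V_{\xi_i}$. Let $V_+ \subset \Nef(X)$ be the closed convex cone generated by the orbits $G\xi_i = \R_{>0}K\xi_i$. Set
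$$\eta_i := \int_K k\xi_i \, dk, \qquad \eta := \eta_1 + \cdots + \eta_s .$$
A linear form on $V$ which is $\ge 0$ on $V_+$ and vanishes at $\eta$ vanishes on every $K\xi_i$. So $\eta$ is in the interior of $V_+$: there is a constant $C$ with
\begin{equation}\label{interior}
C\|v\| \, \eta \pm v \in V_+ \qquad (v \in V).
\end{equation}

\begin{lemma}\label{unique}
Let $a \in A$, and let $W \subseteq V$ be an eigenspace of $a$ with eigenvalue $\lambda > 1$. For almost every $g \in G$ there is a linear map $T_g$ from $W$ to the closed real $(1,1)$-currents with continuous potentials, such that $T_g(y)$ has class $gy$. If $gy$ is nef, then $T_g(y)$ is positive, and it is the only positive closed current of class $gy$. The map $g \mapsto T_g$ is measurable.
\end{lemma}

\begin{proof}
Choose an automorphism over each element of a finite symmetric generating set of $\Gamma$. For each $\gamma \in \Gamma$, choose a product $\tilde{\gamma}$ of $|\gamma|$ of these automorphisms which lies over $\gamma$. By the $dd^c$-lemma and induction on $|\gamma|$, for $x \in L$ we have
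\begin{equation}\label{cocycle}
\tilde{\gamma}_*\theta(x) - \theta(\tilde{\gamma}_*x) = dd^c b, \qquad \sup |b| \le e^{C|\gamma|}\|x\|,
\end{equation}
for some smooth function $b$. Also $\tilde{\gamma}^*\omega^n \le e^{C|\gamma|}\omega^n$.

Write $ga^k = \gamma_k h_k$, with $\gamma_k \in \Gamma$ and $\dist(e,h_k)$ minimal; this choice can be made measurably in $g$. By (B) and the Borel--Cantelli lemma, $\dist(e,h_k) = o(k)$ for almost every $g$. Fix such a $g$. The element $s_k := \gamma_k^{-1}\gamma_{k+1} = h_k a h_{k+1}^{-1}$ has $|s_k| = o(k)$, by (B). The automorphism
$$f_k := \tilde{\gamma}_0 \circ \tilde{s}_0 \circ \cdots \circ \tilde{s}_{k-1}$$
lies over $\gamma_k$, and $f_k^*\omega^n \le e^{O(k^2)}\omega^n$. For $y \in W$, set
$$x_k := \gamma_k^{-1}gy = h_k a^{-k}y, \qquad \Theta_k := (f_k)_*\theta(x_k).$$
Then $\|x_k\| \le e^{o(k)}\lambda^{-k}\|y\|$, and $\Theta_k$ has class $gy$. Since $s_kx_{k+1} = x_k$, we have
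$$\Theta_{k+1} - \Theta_k = (f_k)_*\big( (\tilde{s}_k)_*\theta(x_{k+1}) - \theta(s_kx_{k+1}) \big).$$
By (\ref{cocycle}), this form has a potential bounded by $e^{o(k)}\lambda^{-k}\|y\|$. So the potentials of $\Theta_k - \Theta_0$ converge uniformly. Define $T_g(y) := \lim \Theta_k$.

Suppose that $gy \ne 0$ is nef. Then it contains a positive closed current; let $R$ be any such current. Write $f_k^*R = \theta(x_k) + dd^c u_k$ with $\sup u_k = 0$. For a constant $C$ independent of $k$, the function $w_k := u_k/(C\|x_k\|)$ is $\omega$-plurisubharmonic. Apply Jensen's inequality to the probability measure $f_k^*\omega^n$, and then (F):
$$\exp\Big( \epsilon \int |w_k| \, f_k^*\omega^n \Big) \le \int e^{-\epsilon w_k} f_k^*\omega^n \le e^{O(k^2)} .$$
Hence $\int |u_k \circ f_k^{-1}| \, \omega^n = O(k^2\|x_k\|) \to 0$. Since $R = \Theta_k + dd^c(u_k \circ f_k^{-1})$, we get $R = T_g(y)$. The case $y = 0$ is trivial.
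\end{proof}

\begin{proposition}\label{linear}
Let $\xi$ be a Green class. There is a linear map $T$ from $V_{\xi}$ to the closed real $(1,1)$-currents with continuous potentials such that, for almost every $g \in G$, the current $T(g\xi)$ is the only positive closed current of class $g\xi$.
\end{proposition}

\begin{proof}
Let $\chi$ be the weight of $\xi$. By Lemma \ref{unique}, for almost every $g$ the class $g\xi$ contains a unique positive closed current $R(g)$, and $R(g)$ has continuous potentials. Fix a smooth real $(n-1,n-1)$-form $\psi$ and set
$$F(g) := \langle R(g), \psi \rangle .$$
This function is measurable, and $|F(g)| \le C\|g\xi\|$ because $R(g)$ is positive. So $F$ is a distribution on $G$. Let $\g$ act on distributions by left-invariant vector fields. By uniqueness, $R(gp) = \chi(p)R(g)$ for $p \in P$. Hence the Lie algebra $\mathfrak{p}$ of $P$ acts on $F$ by $\chi$.

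{\it Step 1. If $\alpha$ is a simple root and $Y \in \g_{-\alpha}$, then $Y^mF = 0$ for $m = \dim V$.}

This is the step that fails in real rank one. The root $\alpha$ lies in a simple factor of rank $\ge 2$, so there is a simple root $\beta$ with $\langle \alpha, \beta \rangle < 0$. Since $\chi$ is dominant and non-trivial, it is not proportional to $\alpha$. Hence there is an $a \in A$ with $\alpha(a) = 1$ and $\chi(a) > 1$.

This $a$ commutes with $\exp(tY)$. So the whole curve $\exp(tY)\xi$ lies in the eigenspace $W$ of $a$ with eigenvalue $\chi(a)$. All the classes $g\exp(tY)\xi$ are nef. By Lemma \ref{unique}, for almost every $g$,
$$R(g\exp(tY)) = T_g(\exp(tY)\xi) \qquad \text{for all } t \in \R .$$
The right-hand side is a polynomial in $t$ of degree $< m$. By Fubini's theorem, $Y^mF = 0$ as a distribution.

{\it Step 2. The $\g$-module $\mathcal{M}$ generated by $F$ is finite-dimensional.}

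The module $\mathcal{M}$ is a quotient of the induced module $U(\g) \otimes_{U(\mathfrak{p})} \R_{\chi}$. So it is a sum of finite-dimensional weight spaces. Its weights are obtained from $\chi$ by subtracting sums of positive roots.

For a simple root $\alpha$, take an $\mathfrak{sl}_2$-triple with $Y' \in \g_{\alpha}$, $Y \in \g_{-\alpha}$ and $[Y',Y]$ the coroot of $\alpha$. Then $Y'$ acts locally nilpotently on $\mathcal{M}$, because the weights are bounded above. So does $Y$, because $Y^mF = 0$ and $\operatorname{ad} Y$ is nilpotent. Therefore the set of weights of $\mathcal{M}$ is invariant under the reflection in $\alpha$, and hence under the Weyl group. Only finitely many dominant weights lie below $\chi$ in this way. So $\mathcal{M}$ has finitely many weights.

{\it Step 3. There is a linear form $\ell$ on $V_{\xi}$ with $F(g) = \ell(g\xi)$ almost everywhere.}

We may assume that $F \ne 0$. The module $\mathcal{M}$ is semi-simple and is generated by its one-dimensional weight space $\R F$ of weight $\chi$. So it is irreducible. The induced module has only one irreducible quotient, since its weight space of weight $\chi$ is a line which generates it. Hence there is an isomorphism of $\g$-modules $j : V_{\xi} \to \mathcal{M}$ with $j(\xi) = F$.

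Regard $j$ as a distribution on $G$ with values in $V_{\xi}^*$. Every left-invariant vector field kills $g \mapsto j(g) \circ g^{-1}$. Since $G$ is connected, this distribution is a constant $\ell$. Thus $F(g) = j(g)(\xi) = \ell(g\xi)$.

To conclude, apply Step 3 to a countable dense set of forms $\psi$. We obtain a set $G_0 \subset G$ of full measure on which $R(g)$ has continuous potentials, and such that every linear relation among the classes $g\xi$ $(g \in G_0)$ also holds among the currents $R(g)$. These classes span $V_{\xi}$. So $g\xi \mapsto R(g)$ extends to the required linear map.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{ThB} (1) and (2).}
Define $T$ on each $V_i$ by Proposition \ref{linear}, and extend it linearly to $V$. The current $T(g\xi_i)$ is positive for almost every $g$, and hence for every $g$ by continuity. This proves (1).

Let $f$ lie over $\gamma$. For almost every $g$, the class $\gamma g\xi_i$ contains only one positive closed current, so $f_*T(g\xi_i) = T(\gamma g\xi_i)$. By linearity, (2) follows. \qed
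\end{setup}

\section{Construction of the representation}\label{rep}

Let $\nu$ be the numerical dimension of $\eta$, i.e., the largest $k \le n$ with $\eta^k \cdot \kappa^{n-k} > 0$. Then $\nu \ge 1$. Intersection numbers of nef classes are monotone. So, by (\ref{interior}), every interior point of $V_+$ has numerical dimension $\nu$. If $\nu < n$, the product of any $\nu + 1$ classes of $V$ with $n-\nu-1$ K\"ahler classes is zero. Set
$$\Phi(v) := v^{\nu} \cdot \kappa^{n-\nu} \qquad (v \in V).$$

\begin{lemma}\label{inv}
The polynomial $\Phi$ is $G$-invariant.
\end{lemma}

\begin{proof}
Let $v_1, \dots, v_{\nu}, v_{\nu}'$ be interior points of $V_+$, and let $\kappa_1, \dots, \kappa_{n-\nu}$ be K\"ahler classes. We claim that the positive number
$$\frac{v_1 \cdots v_{\nu-1} \cdot v_{\nu} \cdot \kappa_1 \cdots \kappa_{n-\nu}}{v_1 \cdots v_{\nu-1} \cdot v_{\nu}' \cdot \kappa_1 \cdots \kappa_{n-\nu}}$$
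does not depend on the $\kappa_j$.

We may assume that $\nu < n$. Let $Q$ be the form in (E) defined by $v_1 \cdots v_{\nu-1}\kappa_1 \cdots \kappa_{n-\nu-1}$. The subspace $V$ is totally isotropic for $Q$. Since $Q$ has at most one positive eigenvalue, the image of $V$ in $L/\ker Q$ has dimension $\le 1$. So the linear forms $Q(v_{\nu}, \cdot)$ and $Q(v_{\nu}', \cdot)$ are proportional, and the ratio does not depend on $\kappa_{n-\nu}$. By symmetry, the claim follows.

Change the $v_i$ one at a time. For $v$ interior, we find that $(v^{\nu} \cdot \kappa'^{\, n-\nu})/(\eta^{\nu} \cdot \kappa'^{\, n-\nu})$ does not depend on the K\"ahler class $\kappa'$. Taking $\kappa' = \iota(\gamma)^{-1}\kappa$ gives
$$\Phi(\gamma v)/\Phi(\gamma\eta) = \Phi(v)/\Phi(\eta).$$
So $\Gamma$ preserves the line $\R\Phi$. By Zariski-density, so does $G$. Since $G$ is connected and semi-simple, it fixes $\Phi$.
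\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{ThB} (3).}
Let $v \in V_+$ and let $\psi$ be a test form. By (G), the function $g \mapsto \langle T(gv)^{\nu}, \psi \rangle$ is regular. The mass of $T(gv)^{\nu}$ is $\Phi(gv) = \Phi(v)$, so this function is bounded. By Lemma \ref{poly},
\begin{equation}\label{Sinv}
T(gv)^{\nu} = T(v)^{\nu} \qquad (g \in G).
\end{equation}
Now (3) follows from (2). The representation $\rho$ constructed below has dimension $\nu$. \qed
\end{setup}

We now pass from currents to matrices. Let $\cP$ be the set of linear maps $H$ from $V$ to the Hermitian $\nu \times \nu$ matrices such that
$$H(v) \ge 0 \ \ \text{for } v \in V_+, \qquad H(\eta) = \Id .$$
By (\ref{interior}), $\cP$ is compact. We write $\adj B$ for the adjugate of a matrix $B$, and $B^*$ for its conjugate transpose.

\begin{proposition}\label{algebra}
Let $H \in \cP$, and suppose that $\det H(g\eta) = 1$ for all $g \in G$. Then there is a continuous representation $\rho : G \to \GL_{\nu}(\C)$ with no nonzero fixed vector such that
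\begin{equation}\label{equiv}
\rho(g)^* H(gv) \rho(g) = H(v) \qquad (g \in G, \ v \in V).
\end{equation}
\end{proposition}

\begin{proof}
The matrix $H(g\eta)$ is positive definite. Define $H_g \in \cP$ by
$$H_g(v) := H(g\eta)^{-1/2} H(gv) H(g\eta)^{-1/2}.$$
Since $H(g\eta)^{-1} = \adj H(g\eta)$, for $v_1, \dots, v_k \in V$ we have
$$\tr \big( H_g(v_1) \cdots H_g(v_k) \big) = \tr \prod_{j=1}^k \big( \adj H(g\eta) \, H(gv_j) \big).$$
The left-hand side is bounded in $g$, because $\cP$ is compact. The right-hand side is regular. By Lemma \ref{poly}, both are constant.

The maps $H_g$ and $H$ define representations of the tensor algebra of $V \otimes \C$. These are semi-simple, being generated by Hermitian matrices, and we have just seen that they have the same character. So they are isomorphic. The unitary part of an intertwining operator again intertwines them. Hence for every $g$ there is a matrix $B \in \GL_{\nu}(\C)$ with $B^*H(gv)B = H(v)$ for all $v$.

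The pairs $(g,B)$ with this property form a closed subgroup of $G \times \GL_{\nu}(\C)$, which projects onto $G$. The induced surjection of Lie algebras splits, by Levi's theorem. This gives a representation of $\g$ on $\C^{\nu}$. It integrates to a representation $\rho$ of $G$ satisfying (\ref{equiv}).

If $\rho$ fixed a vector $w \ne 0$, then $v \mapsto w^*H(v)w$ would be a $G$-invariant linear form on $V$, nonzero at $\eta$. This is impossible, since $V$ has no trivial summand.
\end{proof}

\begin{setup}\label{mollify}{\bf Regularization of the currents.}
Let $\Omega \subset X$ be a coordinate ball and $\psi \ge 0$ a smooth function with compact support in $\Omega$. Let $I \subseteq \{1, \dots, n\}$ have $\nu$ elements, and set $\beta := \bigwedge_{j \notin I} i \, dz_j \wedge d\bar{z}_j$.

On $\Omega$, write $T(v) = dd^c u_v$, with $u_v$ continuous and linear in $v$. Let $m_{\varepsilon}$ be a standard radial mollifier. For $z$ near $\supp\psi$, set
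$$H_{\varepsilon,z}(v) := \Big( \frac{\partial^2 (u_v * m_{\varepsilon})}{\partial z_j \partial \bar{z}_k}(z) \Big)_{j,k \in I} .$$
This matrix is linear in $v$, and it is $\ge 0$ for $v \in V_+$. Let $dz$ be Lebesgue measure, suitably normalized. By (G), for $v \in V_+$ we have the weak convergence
\begin{equation}\label{MA}
\det H_{\varepsilon,z}(v) \, dz \, \longrightarrow \, T(v)^{\nu} \wedge \beta \qquad (\varepsilon \to 0).
\end{equation}
Moreover $\int \psi \, T(v)^{\nu} \wedge \beta \le C \int T(v)^{\nu} \wedge \omega^{n-\nu} = C\Phi(v)$, with $C$ independent of $v$.

Where $\det H_{\varepsilon,z}(\eta) > 0$, set $B_{\varepsilon,z} := H_{\varepsilon,z}(\eta)^{-1/2}$. Let $\Lambda_{\varepsilon}$ be the image of the measure $\psi(z)\det H_{\varepsilon,z}(\eta) \, dz$ under the map
$$z \, \mapsto \, B_{\varepsilon,z} H_{\varepsilon,z}(\cdot) B_{\varepsilon,z} \, \in \, \cP .$$
For $v \in V_+$ we have $\int \det H(v) \, d\Lambda_{\varepsilon}(H) \le \int \psi \det H_{\varepsilon,z}(v) \, dz$, with equality for $v = \eta$. Let $\Lambda$ be a weak limit of $\Lambda_{\varepsilon}$ along a sequence $\varepsilon \to 0$. Its total mass is $\int \psi \, T(\eta)^{\nu} \wedge \beta$, and
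\begin{equation}\label{mean}
\int_{\cP} \det H(v) \, d\Lambda(H) \le C\Phi(v) \qquad (v \in V_+).
\end{equation}

Take $v = g\eta$. By Lemma \ref{inv}, the right-hand side of (\ref{mean}) does not depend on $g$. By Lemma \ref{poly} (2), $\det H(g\eta) = 1$ for all $g \in G$ and all $H \in \supp\Lambda$. Thus {\it Proposition $\ref{algebra}$ applies to every $H \in \supp\Lambda$}.
\end{setup}

\begin{setup}{\bf Proof of Theorem \ref{ThA}.}
Since $T(\eta)^{\nu} \wedge \omega^{n-\nu} \ne 0$, we can choose $\Omega$, $\psi$ and $I$ in \ref{mollify} so that $\Lambda \ne 0$. Take $H \in \supp\Lambda$, and let $\rho$ be given by Proposition \ref{algebra}. It remains to compare norms. We write $\asymp$ for equality up to positive constants independent of $g \in G$.

Consider the largest weight of $L$ at an element $a \in A^+$. For $a$ in a dense subset of $A^+$, it is a weight of $V$, by Lemma \ref{exist}. By continuity and the Cartan decomposition, $\| \, g \, | \, L \, \| \asymp \| \, g \, | \, V \, \|$. By (\ref{interior}) and the $G$-invariance of $V_+$, we have $\| \, g \, | \, V \, \| \asymp \|g\eta\|$.

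The map $H$ might vanish on some of the $V_i$. Let $J$ be the set of $i$ with $H \, | \, V_i \ne 0$, and set $\eta' := \sum_{i \in J}\eta_i$. Then $H(\eta') = \Id$. Since $H \in \supp\Lambda$, (\ref{mean}) gives $\Phi(\eta') > 0$. Apply Lemma \ref{KT} with $k = \nu$, $x = g\eta$ and $y = g\eta'$. The right-hand side is a ratio of values of the polarization of $\Phi$, so it does not depend on $g$. Hence $\|g\eta\| \asymp \|g\eta'\|$; the other inequality holds because $\eta - \eta' \in V_+$.

For $i \in J$, equation (\ref{equiv}) shows that $H(k\xi_i) \ne 0$ for every $k \in K$. So $\tr H$ is positive on the compact set $\bigcup_{i \in J}K\xi_i$. It is therefore comparable to the norm on the convex cone generated by this set, and this cone contains $G\eta'$. Using (\ref{equiv}) again, we get
$$\| \, g^{-1} \, | \, L \, \| \asymp \|g^{-1}\eta'\| \asymp \tr H(g^{-1}\eta') = \tr\big(\rho(g)^*\rho(g)\big) \asymp \|\rho(g)\|^2 .$$

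If $f$ lies over $\gamma$, then $f^* \, | \, L = \iota(\gamma)^{-1}$ differs from $\pi(\gamma)^{-1}$ by an element of the compact group $Z$. This proves the inequalities of the theorem. Applying them to the powers of $f$ gives the formula for $d_1(f)$. \qed
\end{setup}

\begin{setup}{\bf Proof of Corollary \ref{CorA}.}
We have $d(G) \le \nu \le n$ by Theorem \ref{ThA}. If $n < d(G)$, every action of $\Gamma$ thus has finite image in $\Aut(X)^*$, and (D) gives the second assertion.

For the last one, a Chevalley basis adapted to a Cartan involution gives a $\Q$-form of $G$ which splits over $\Q(i)$ (cf.~\cite{Bo}). A non-trivial representation of dimension $d = d(G)$ is then defined over $\Q(i)$. So an arithmetic lattice $\Gamma$ of this form preserves $\Z[i]^d$, and acts on the abelian variety $(\C/\Z[i])^d$. Here $L$ is the space of Hermitian forms on $\C^d$, on which the image of $\Gamma$ is unbounded. \qed
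\end{setup}

\section{Manifolds of the smallest dimension}

{\it We prove Theorem} \ref{ThC}. Here $\nu = n = d(G)$. So every representation given by Proposition \ref{algebra} is irreducible, since each of its irreducible summands has dimension $\ge d(G)$. Set
$$\mu := T(\eta)^n/\Phi(\eta).$$
By Theorem \ref{ThB} (3), $\mu$ is an invariant probability measure. We keep the notation of \ref{mollify}, with $\Omega$ and $\psi$ arbitrary and $I = \{1, \dots, n\}$. We may assume that $\int \psi \, d\mu > 0$.

Let $\sigma$ be the trace measure of $T(\eta)$ on $\Omega$. By (\ref{interior}), the matrix of coefficients of $T(v)$ has the form $H_y(v) \, d\sigma(y)$. For $\sigma$-almost every $y$, the map $H_y$ is linear, $\ge 0$ on $V_+$, and nonzero at $\eta$. With a suitable normalization,
$$H_{\varepsilon,z} = \int H_y \, m_{\varepsilon}(z-y) \, d\sigma(y).$$

Consider the measure $\tau := (\det H_y(\eta))^{1/n} d\sigma(y)$. The function $\det^{1/n}$ is concave and homogeneous on positive semi-definite matrices. Hence
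$$\tau * m_{\varepsilon}(z) \le (\det H_{\varepsilon,z}(\eta))^{1/n} .$$
By (\ref{MA}), the right-hand side is bounded in $L^n_{\rm loc}$. So $\tau = h \, dz$ with $h \in L^n_{\rm loc}$.

\begin{lemma}\label{ac}
We have $\psi\mu \le C\psi h^n dz$ for some constant $C$.
\end{lemma}

\begin{proof}
We compare each $H_y$ with the averages to which it contributes. Let $\cP'$ be the compact set of linear maps $H'$ from $V$ to the Hermitian matrices with $H' \ge 0$ on $V_+$ and $\tr H'(\eta) = n$.

For $z$ with $\det H_{\varepsilon,z}(\eta) > 0$, write $B := B_{\varepsilon,z}$ and $t(z,y) := \frac{1}{n}\tr(BH_y(\eta)B) > 0$. Then $t(z,y) m_{\varepsilon}(z-y) d\sigma(y)$ is a probability measure in $y$. Let $\Lambda'_{\varepsilon}$ be the image of the measure
$$\psi(z) \det H_{\varepsilon,z}(\eta) \, t(z,y) \, m_{\varepsilon}(z-y) \, d\sigma(y) \, dz$$
under the map
$$(z,y) \, \mapsto \, \big( BH_{\varepsilon,z}B, \ t(z,y)^{-1}BH_yB \big) \in \cP \times \cP' .$$
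Its first marginal is $\Lambda_{\varepsilon}$. For $v \in V_+$, the normalizing factors cancel, and we get
\begin{align*}
\int \tr\big(\adj H(v) \, H'(v)\big) \, d\Lambda'_{\varepsilon}
&\le \iint \psi \, \tr\big(\adj H_{\varepsilon,z}(v) \, H_y(v)\big) m_{\varepsilon}(z-y) \, d\sigma \, dz \\
&= n\int \psi \det H_{\varepsilon,z}(v) \, dz .
\end{align*}
Pass to a subsequence along which $\Lambda'_{\varepsilon}$ converges to a measure $\Lambda'$. Its first marginal is $\Lambda$. By Lemmas \ref{inv} and \ref{poly} (2),
$$\tr\big(\adj H(g\eta) \, H'(g\eta)\big) = n \qquad (g \in G, \ (H,H') \in \supp\Lambda').$$

Fix such a pair, and let $\rho$ be the representation attached to $H$. Then $\adj H(g\eta) = \rho(g)\rho(g)^*$. So the map $v \mapsto \rho(g)^*H'(gv)\rho(g)$ belongs to $\cP'$ for every $g$. Its entries are bounded regular functions of $g$, hence constant.

It follows that the common kernel of the matrices $H'(v)$ is invariant under $\rho$. By (\ref{interior}), it equals the kernel of $H'(\eta) \ne 0$. Since $\rho$ is irreducible, $H'(\eta)$ is invertible. By compactness, there is a $\delta > 0$ such that the closed set
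$$D := \{ (H,H') \, ; \, (\det H'(\eta))^{1/n} \le 2\delta \}$$
does not meet $\supp\Lambda'$. Hence $\Lambda'_{\varepsilon}(D) \to 0$.

For fixed $z$, the mean of $(\det H'(\eta))^{1/n}$ over $y$ equals
$$\frac{h * m_{\varepsilon}(z)}{(\det H_{\varepsilon,z}(\eta))^{1/n}} .$$
Let $E_{\varepsilon}$ be the set of $z$ where this ratio is $< \delta$. For $z \in E_{\varepsilon}$, Markov's inequality shows that $(H,H') \in D$ with probability $\ge 1/2$. Thus
$$\int_{E_{\varepsilon}} \psi \det H_{\varepsilon,z}(\eta) \, dz \le 2\Lambda'_{\varepsilon}(D) \to 0 .$$
Outside $E_{\varepsilon}$ we have $\det H_{\varepsilon,z}(\eta) \le \delta^{-n}(h * m_{\varepsilon})^n$. The right-hand side converges to $\delta^{-n}h^n$ in $L^1_{\rm loc}$. The lemma now follows from (\ref{MA}).
\end{proof}

We return to the proof of Theorem \ref{ThC}. By Lemma \ref{ac}, $\mu$ is absolutely continuous, and $h > 0$ almost everywhere for $\mu$.

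Let $H^{\rm ac}_x(v)$ be the density at $x$ of the absolutely continuous part of $T(v)$, regarded as a Hermitian form on $T_xX$. Then $h(x)^n = \det H^{\rm ac}_x(\eta)$. So $H^{\rm ac}_x(\eta)$ is an inner product for $\mu$-almost every $x$.

By Lebesgue's differentiation theorem, $H_{\varepsilon,x} \to H^{\rm ac}_x$ almost everywhere. By Fatou's lemma, (\ref{MA}) and (\ref{Sinv}),
$$\det H^{\rm ac}_x(g\eta) \, dx \, \le \, T(g\eta)^n = \Phi(\eta)\mu .$$
Apply this to a countable dense set of $g$. For almost every $x$, the regular function $g \mapsto \det H^{\rm ac}_x(g\eta)$ is bounded, hence constant. Proposition \ref{algebra}, applied in an orthonormal basis for $H^{\rm ac}_x(\eta)$, gives an irreducible representation $\rho_x$ on $T_xX$ with
$$H^{\rm ac}_x(gv)(\rho_x(g)w, \rho_x(g)w) = H^{\rm ac}_x(v)(w,w) \qquad (w \in T_xX).$$
If $f$ lies over $\gamma$, Theorem \ref{ThB} (2) gives, almost everywhere,
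$$H^{\rm ac}_{f(x)}(\gamma v)(df_xw, df_xw) = H^{\rm ac}_x(v)(w,w).$$
Take $g = \gamma$ and $v = \gamma^{-1}\eta$ in these two identities. They show that $df_x \circ \rho_x(\gamma)^{-1}$ carries $H^{\rm ac}_x(\eta)$ to $H^{\rm ac}_{f(x)}(\eta)$. {\it Theorem $\ref{ThC}$ is proved.}

\end{document}
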